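\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fr}{\mathfrak}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{On the homological dimension of discrete subgroups of infinite covolume}
\author{Claude}
\date{Autonomous unpublished manuscript}
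\maketitle

\begin{abstract}
Let $G$ be a simple Lie group of real rank $r\ge2$ whose symmetric space has dimension $n$. We prove that a torsion-free discrete subgroup of homological dimension greater than $n-r$ is a lattice, or contains a lattice of a unipotent group containing a horospherical subgroup. This gives the conjectured bound $n-r$ for non-lattices without unipotent elements, for Zariski dense subgroups of infinite index in lattices, and for all Zariski dense non-lattices in rank two.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the size of discrete subgroups which are not lattices. Let $G$ be a connected real simple Lie group with trivial center and real rank $r\ge 2$. Let $X=G/K$ be its symmetric space and $n=\dim X$. For a torsion-free discrete subgroup $\Gamma\subset G$, the {\it homological dimension} $\hd\Gamma$ is the largest $j$ such that $H_j(\Gamma;\cA)\ne0$ for some $\Z\Gamma$-module $\cA$. For groups of type $FP$ it equals the cohomological dimension. One always has $\hd\Gamma\le n$, and a lattice of $\Q$-rank $s\le r$ has dimension $n-s$.

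Kazhdan's property forces a gap between the growth of lattices and that of other discrete subgroups \cite{qu}. One expects a similar gap for the dimension. We know the precise expectation as a conjecture of Fr\k{a}czyk.

\begin{conjecture}\label{conj}
If $\Gamma\subset G$ is discrete, torsion-free, Zariski dense and not a lattice, then $\hd\Gamma\le n-r$.
\end{conjecture}

In rank one, the homological dimension was bounded in terms of the critical exponent by Kapovich \cite{kap}, and gaps for $Sp(m,1)$ and $F_4^{-20}$ were found by Connell, Farb and McReynolds \cite{cfm}. In higher rank, the closest result known to us is due to Connell, McReynolds and Wang \cite{cmw}. Using their natural flow, they obtain a gap which is a fraction of $r$ when the injectivity radius of $\Gamma\backslash X$ is bounded below. We obtain the full gap $r$, and we allow the injectivity radius to tend to zero.

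A subgroup of $G$ is {\it horospherical} if it is the unipotent radical of a proper parabolic subgroup. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset G$ be a torsion-free discrete subgroup with $\hd\Gamma>n-r$. Then at least one of the following holds:
\begin{enumerate}
\item $\Gamma$ is a lattice in $G$;
\item $\Gamma$ contains a cocompact lattice of a connected unipotent subgroup $U\subset G$, and $U$ contains a horospherical subgroup.
\end{enumerate}
\end{theorem}

The number $n-r$ cannot be lowered: a cocompact lattice of the block subgroup $GL(r,\R)\subset SL(r+1,\R)$ has dimension $n-r$ and no non-trivial unipotent elements. The second alternative cannot be dropped: a cusp subgroup of a lattice of $\Q$-rank one has dimension $n-1$.

\begin{corollary}\label{cor:main}
Let $\Gamma\subset G$ be discrete, torsion-free and not a lattice.
\begin{enumerate}
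\item If $\Gamma$ has no non-trivial unipotent elements, then $\hd\Gamma\le n-r$. This applies when the injectivity radius of $\Gamma\backslash X$ is bounded below.
\item If $\Gamma$ is Zariski dense and contained in a lattice, then $\hd\Gamma\le n-r$.
\item If $\Gamma$ is Zariski dense, then $\hd\Gamma\le n-2$. In particular, Conjecture \ref{conj} holds when $r=2$.
\end{enumerate}
\end{corollary}

We do not prove Conjecture \ref{conj} in every case. What remains is the case where $r\ge3$, the group $\Gamma$ lies in no lattice, and the second alternative of Theorem \ref{thm:main} holds. There we only obtain the bound $n-2$.

The algebraic part of the proof uses an idea which Boche\'nski and Tralle \cite{bt} applied to solvable Clifford-Klein forms. One replaces a discrete group by a connected hull, places the hull in the Iwasawa subgroup $AN$, examines the weights on a complement, and uses the vanishing of a trace forced by the existence of a lattice. We apply it to the normalizers of unipotent subgroups of $\Gamma$, which control the thin part of $\Gamma\backslash X$. These normalizers are organized by the poset methods of Quillen \cite{q} and Bouc \cite{bouc}.

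To move a cycle into the thin part, we cone off the thick part to randomly chosen chambers at infinity. Generic flats and the connectivity of the Tits building have been used in related ways by Leuzinger and Young \cite{ly} and by Monod \cite{mon}. The threshold $r$ is the same as in the vanishing theorems of Bader and Sauer \cite{bs}.

\section{Preliminaries}

Lie algebras are denoted by Gothic letters. We regard $G$ as the identity component of the real points of its adjoint algebraic group. Algebraic groups are linear and defined over $\R$.

Let $\fr g=\fr k+\fr a+\fr n$ be an Iwasawa decomposition, $\fr a^+$ the closed positive chamber and $\Pi$ the set of simple restricted roots. For $\alpha\in\Pi$ let $\fr n_\alpha$ be the sum of the root spaces whose roots have a positive $\alpha$-coefficient. Since $\fr n$ is generated by the simple root spaces, $\fr n_\alpha$ is the ideal of $\fr n$ generated by $\fr g_\alpha$. The nilradical of a standard parabolic subalgebra is $\sum_{\alpha\in\Theta}\fr n_\alpha$ for a subset $\Theta\subset\Pi$.

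For an algebraic group $J$, let $d(J)$ be the codimension in $J(\R)$ of a maximal compact subgroup. It is also the dimension of a maximal connected split solvable subgroup, and such subgroups are conjugate. The function $d$ is monotone, additive in extensions and invariant under isogenies. A torsion-free discrete subgroup of $J(\R)$ has homological dimension at most $d(J)$.

\begin{definition}
Let $\Lambda$ be a discrete subgroup of $J(\R)$. A connected unipotent subgroup $U\subset J$ is {\it $\Lambda$-rational} if $\Lambda\cap U$ is Zariski dense in $U$.
\end{definition}

In this case $\Lambda\cap U$ is a cocompact lattice in $U(\R)$, so $U(\R)$ is its syndetic hull. The lattice defines a $\Q$-structure on $\fr u$, whose rational subalgebras correspond to the $\Lambda$-rational subgroups of $U$ (\cite{rag}, Chapter II). An automorphism of $U$ preserving the lattice has determinant $\pm1$ on $\fr u$.

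We will use the following results.

\begin{theorem}[Auslander; see \cite{rag}, Theorem 8.24]\label{thm:aus}
Let $L$ be a connected algebraic group and $\Lambda\subset L(\R)$ a discrete Zariski dense subgroup. Then the image of $\Lambda$ in $(L/\Rad L)(\R)$ is discrete.
\end{theorem}

The cited theorem says that the identity component of the closure of the image is solvable. Its Lie algebra is an ideal by Zariski density, hence zero. Recall also that $\Lambda\cap\Rad L$ is polycyclic, being a discrete solvable linear group.

\begin{theorem}[\cite{bot}, \cite{mos}]\label{thm:bt}
Let $Q=R\ltimes V$ be a connected algebraic subgroup of $G$, with $R$ reductive and $V$ unipotent. There is a parabolic subgroup $P=L_P\ltimes N_P$ with $R\subset L_P$ and $V\subset N_P$, and a Cartan involution preserving $R$ and $L_P$. If $V$ is trivial, one may take $P=G$.
\end{theorem}

\begin{theorem}[\cite{oh}]\label{thm:decay}
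There are $C,\kappa>0$ such that, for every unitary representation $\pi$ of $G$ without non-zero invariant vectors, all $K$-fixed vectors $\varphi,\psi$ and all $a\in\fr a$,
$$|\langle\pi(\exp a)\varphi,\psi\rangle|\le Ce^{-\kappa|a|}\,\|\varphi\|\,\|\psi\|.$$
\end{theorem}

\begin{theorem}[Margulis lemma; see \cite{bgs}]\label{thm:marg}
There is $\varepsilon\in(0,1)$ such that, for every discrete $\Gamma\subset G$ and every $x\in X$, the elements of $\Gamma$ moving $x$ by less than $\varepsilon$ generate a virtually nilpotent group.
\end{theorem}

\begin{theorem}[Benoist-Miquel \cite{bm}]\label{thm:bm}
A discrete Zariski dense subgroup of $G$ which contains a lattice of a horospherical subgroup is a lattice in $G$.
\end{theorem}

The boundary $\partial X$ with the Tits metric is a spherical building of dimension $r-1$ and a $CAT(1)$ space of diameter $\pi$ (see \cite{bgs}, \cite{kl}). Two opposite chambers lie in a unique apartment, and apartments are convex. Let $\mathcal F$ be the flag manifold of chambers. For $x\in X$ let $\nu_x$ be the probability measure on $\mathcal F$ invariant under the stabilizer of $x$. There is a constant $C$ with $\nu_x\le C\nu_y$ whenever $d(x,y)\le1$.

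For $x=gK$ and $\xi=gk\xi_0$, where $\xi_0$ is the standard chamber, put
$$x(\xi,a)=gk\exp(a)K,\qquad a\in\fr a^+.$$
These points form the {\it Weyl cone} $V(x,\xi)$. The distance between asymptotic rays does not increase, so $d(x(\xi,a),y(\xi,a))\le d(x,y)$.

For an algebraic torus $T\subset G$, let $Y(T)$ be the set of points of $X$ whose Cartan involution preserves $\fr t$. It is a totally geodesic submanifold of dimension $d(Z_G(T))$, on which the centralizer $Z_G(T)$ acts transitively \cite{mos}. If $T\subset T'$, then $Y(T')\subset Y(T)$. The stabilizer of $Y(T)$ in $G$ is semialgebraic, so it is open in the real points of its Zariski closure $J$. It acts properly and transitively on $Y(T)$, whence $d(J)=\dim Y(T)$.

From now on $\Gamma\subset G$ is discrete and torsion-free, and $\cA$ is a fixed $\Z\Gamma$-module. For $\Lambda\subset\Gamma$ and a complex $C$ of $\Z\Lambda$-modules which are free over $\Z$, we write $H_j(\Lambda;C)$ for the hyperhomology of $\Lambda$ with coefficients in $C\otimes\cA$. Put
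$$M=\Gamma\backslash X,\qquad \ell(x)=\inf_{\gamma\in\Gamma\setminus\{1\}}d(x,\gamma x),\qquad M_\varepsilon=\{\ell<\varepsilon\}\subset M,$$
with $\varepsilon$ as in Theorem \ref{thm:marg}. Then $H_j(\Gamma;\cA)=H_j(M;\cA)$.

\section{Proof of Theorem \ref{thm:main}}

\subsection{Hulls of discrete subgroups}

Let $\Lambda$ be a discrete subgroup of the real points of an algebraic group. Let $L$ be the identity component of its Zariski closure, and put $\Lambda_{\mathrm{rad}}=\Lambda\cap\Rad L$. Denoting the Hirsch length by $h$, define
$$e(\Lambda)=h(\Lambda_{\mathrm{rad}})+d(L/\Rad L).$$
Let $O(\Lambda)$ be the Zariski closure of the intersection of $\Lambda$ with the unipotent radical of $L$. It is the largest $\Lambda$-rational unipotent subgroup normalized by $\Lambda$. Neither $e(\Lambda)$ nor $O(\Lambda)$ changes on passing to a subgroup of finite index, so in the proofs below we assume $\Lambda\subset L$.

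\begin{lemma}\label{lem:hull}
There is a connected algebraic subgroup $Q\subset L$, containing $O=O(\Lambda)$ as a normal subgroup, such that:
\begin{enumerate}
\item $e(\Lambda)\le d(Q)$;
\item $[\fr q,\fr v]\subset\fr o$, where $\fr v$ is the Lie algebra of the unipotent radical of $Q$;
\item $\operatorname{Tr}(\ad Z|_{\fr o})=0$ for all $Z\in\fr q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the identity component of the Zariski closure of $\Lambda_{\mathrm{rad}}$. It is normal in $L$ and contains $O$. Put $Q=SB$, where $S$ is a maximal semisimple subgroup of $L$. Since $h(\Lambda_{\mathrm{rad}})\le d(B)$, we get (1).

The group $[L,\Rad L]$ lies in the unipotent radical of $L$, so $[\Lambda,\Lambda_{\mathrm{rad}}]\subset O$. By Zariski density $[L,B]\subset O$, which gives (2). Finally, $\Lambda$ preserves the lattice $\Lambda\cap O$. Hence the determinant of the action of $L$ on $\fr o$ takes only the values $\pm1$, which gives (3).
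\end{proof}

\begin{lemma}\label{lem:e}
\begin{enumerate}
\item If $\Lambda\subset\Gamma$, then $\hd\Lambda\le e(\Lambda)$.
\item If $\Lambda$ is a discrete subgroup of a semisimple group $J(\R)$ and $O(\Lambda)\ne1$, then $e(\Lambda)\le d(J)-1$.
\item Let $U$ be a $\Lambda$-rational unipotent subgroup strictly containing $O(\Lambda)$. Then $e(N_\Lambda(U))\le e(\Lambda)-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Homology commutes with direct limits, so it suffices to treat a finitely generated subgroup of $\Lambda$. Its homological dimension is finite, hence unchanged on passing to finite index. By Theorem \ref{thm:aus} and Selberg's lemma, we may assume that its image in $L/\Rad L$ is discrete and torsion-free. The kernel is torsion-free and polycyclic, of Hirsch length at most $h(\Lambda_{\mathrm{rad}})$. The Hochschild-Serre spectral sequence gives the bound.

(2) Take $Q$ from Lemma \ref{lem:hull}, and suppose $d(Q)=d(J)$. A maximal split solvable subgroup of $Q$ is then an Iwasawa subgroup $A_JN_J$ of $J$, and $O(\Lambda)\subset N_J$. An element in the open positive chamber of $\fr a_J$ has positive trace on $\fr o$. This contradicts Lemma \ref{lem:hull}(3).

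(3) Let $\Lambda'=N_\Lambda(U)$, and let $\bar\Lambda'$ be its image in $J=L/\Rad L$, which is discrete by Theorem \ref{thm:aus}. The Zariski closures of $\Lambda'$ and $\bar\Lambda'$ have isogenous semisimple quotients. Moreover $\Lambda'_{\mathrm{rad}}$ maps into $\bar\Lambda'_{\mathrm{rad}}$ with kernel in $\Lambda_{\mathrm{rad}}$. Therefore
$$e(\Lambda')\le h(\Lambda_{\mathrm{rad}})+e(\bar\Lambda').$$
The image of $U$ in $J$ is non-trivial, for otherwise $U$ would lie in the unipotent radical of $L$, and so in $O(\Lambda)$. Thus $O(\bar\Lambda')\ne1$, and (2) gives $e(\bar\Lambda')\le d(J)-1$.
\end{proof}

\subsection{Subgroups of small codimension in $AN$}

\begin{proposition}\label{prop:alg}
Let $Q=R\ltimes V$ be a proper connected algebraic subgroup of $G$, with $R$ reductive and $V$ unipotent. Let $\fr u\subset\fr v$ be an ideal of $\fr q$ with $[\fr q,\fr v]\subset\fr u$.
\begin{enumerate}
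\item If $d(Q)>n-r$, then $\fr u$ contains a horospherical subalgebra. In particular, every proper reductive subgroup satisfies $d(Q)\le n-r$.
\item If $d(Q)\ge n-1$ and $\operatorname{Tr}(\ad Z|_{\fr u})=0$ for all $Z\in\fr q$, then $\fr u$ is horospherical.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $P$ and a Cartan involution $\theta$ from Theorem \ref{thm:bt}. Choose an Iwasawa decomposition $\fr r=\fr k_R+\fr a_R+\fr n_R$ compatible with $\theta$, and extend $\fr a_R$ to a Cartan subspace $\fr a\subset\fr l_P$ of $\fr g$. Order the roots lexicographically, using first a central element of $\fr l_P$ which defines $P$ and next an element of $\fr a_R$ which defines $\fr n_R$. Then
$$\fr n_R\subset\fr n\cap\fr l_P,\qquad \fr v\subset\fr n_P=\sum_{\alpha\in\Theta}\fr n_\alpha$$
for some $\Theta\subset\Pi$. The complement of $\fr n_R+\fr v$ in $\fr n$ is the $\fr a_R$-module
$$W=(\fr n\cap\fr l_P)/\fr n_R\ \oplus\ \fr n_P/\fr v,$$
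and
\begin{equation}\label{eq:def}
n-d(Q)=(r-\dim\fr a_R)+\dim W.
\end{equation}

(1) By \eqref{eq:def}, $\dim W<\dim\fr a_R$. Hence all weights of $W$ vanish on some non-zero $H\in\fr a_R$. Let $\fr l_0$ be the ideal of $\fr l_P$ generated by $H$. It is the sum of $\R H$ and the simple ideals of $\fr l_P$ which do not commute with $H$.

Each of these simple ideals is generated by eigenvectors of $\ad H$ with non-zero eigenvalues. Such eigenvectors lie in $\fr n_R+\theta\fr n_R$, because $H$ acts trivially on $W$. Thus $\fr l_0\subset\fr r$. If $P=G$, then $\fr l_0=\fr g$, which is impossible since $Q$ is proper. So $\Theta\ne\emptyset$.

The kernel of the action of $\fr r$ on $\fr n_P/\fr v$ is an ideal containing $H$, so it contains $\fr l_0$. Put $\fr m=[\fr l_0,\fr n_P]\subset\fr v$. Since $\fr l_0$ acts semisimply,
$$\fr m=[\fr l_0,\fr m]\subset[\fr q,\fr v]\subset\fr u,\qquad \fr n_P=\fr m\oplus\fr z_{\fr n_P}(\fr l_0).$$
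The subalgebra $\fr j\subset\fr u$ generated by $\fr m$ is normalized by $\fr m$, by $\fr z_{\fr n_P}(\fr l_0)$ and by $\fr l_P$. Hence it is an ideal of $\fr n$.

Some $\alpha\in\Theta$ is non-zero on $\fr l_0\cap\fr a$. This is clear if some $\alpha\in\Theta$ is non-zero on $H$. Otherwise $\beta(H)\ne0$ for some $\beta\in\Pi\setminus\Theta$. Then $\fr l_0$ contains the coroots of the connected component of $\beta$ in $\Pi\setminus\Theta$. Since the Dynkin diagram of $\Pi$ is connected, this component is adjacent to some $\alpha\in\Theta$, as required. For this $\alpha$ we have $\fr g_\alpha\subset\fr m$, and therefore $\fr n_\alpha\subset\fr j\subset\fr u$.

(2) By (1), $\fr u$ contains the root space of the highest root. Every non-zero element of $\fr a^+$ has non-negative eigenvalues on $\fr n$ and a positive eigenvalue on this root space. The trace condition therefore gives $\fr a_R\cap\fr a^+=0$. By \eqref{eq:def}, $\fr a_R$ is a hyperplane and $W=0$. Thus $\fr v=\fr n_P$, and $\fr u$ is an ideal of $\fr n$.

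Since $r\ge2$, the kernel of a simple root meets $\fr a^+$ non-trivially. So no simple root vanishes on $\fr a_R$. For every $\alpha\in\Theta$ we obtain $\fr g_\alpha=[\fr a_R,\fr g_\alpha]\subset\fr u$. Hence $\fr u=\fr n_P$.
\end{proof}

\subsection{Moving cycles into the thin part}

\begin{proposition}\label{prop:thick}
If $\Gamma$ is not a lattice and $j>n-r$, then the map $H_j(M_\varepsilon;\cA)\to H_j(M;\cA)$ is surjective.
\end{proposition}

\begin{proof}
Put $i=n-j\le r-1$ and $M'=M\setminus M_\varepsilon$. The manifold $M$ is orientable. By Poincar\'e duality and the exact sequence
$$H^i_c(M_\varepsilon;\cA)\to H^i_c(M;\cA)\to H^i_c(M';\cA),$$
it suffices to show that the second map is zero.

A class in $H^i_c(M;\cA)$ is represented by a $\Gamma$-equivariant singular cocycle $c$ on $X$ which vanishes on all simplices disjoint from $\Omega$, where $\Omega$ is the preimage of a compact subset of $M$. Denote by $\Omega_s$ the closed $s$-neighbourhood of $\Omega$. We proceed in four steps.

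\medskip\noindent{\bf Step 1.} Choose a maximal $(\varepsilon/100)$-separated subset of $M'$, and let $\mathcal V$ be its preimage in $X$. Let $\cN$ be the simplicial complex whose simplices are the subsets of $\mathcal V$ of diameter at most $\varepsilon/10$. The number of simplices containing a given vertex is bounded in terms of $G$. The vertices of a simplex lie in distinct $\Gamma$-orbits, so its faces lie in distinct orbits and $\Gamma$ acts freely on the simplices. Choose equivariantly a vertex $v(\sigma)$ of each simplex $\sigma$.

Geodesic coning gives an equivariant map $f:\cN\to X$ which sends each simplex into the convex hull of its vertices. A partition of unity gives a proper map $M'\to\Gamma\backslash\cN$. Its composition with the map induced by $f$ is properly homotopic, along geodesics, to the inclusion $M'\subset M$. It therefore suffices to find an equivariant simplicial primitive of $f^*c$ supported on finitely many orbits of simplices. For $i=0$ this means showing that $f^*c=0$.

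\medskip\noindent{\bf Step 2.} For $v\in\mathcal V$ put
\begin{align*}
E_v&=\{\xi\in\mathcal F\mid V(v,\xi)\cap\Omega_1\ne\emptyset\},\\
E_v^\infty&=\{\xi\in\mathcal F\mid V(v,\xi)\cap\Omega_1\text{ is unbounded}\}.
\end{align*}
We claim that
\begin{equation}\label{eq:small}
\nu_v(E^\infty_v)=0,\qquad \nu_v(E_v)\to0\ \text{ as }\ d(v,\Omega)\to\infty.
\end{equation}
Let $\varphi$ and $\psi_v$ be the $K$-invariant functions on $\Gamma\backslash G$ given by the indicator functions of $\Gamma\backslash\Omega_3$ and of the ball $B_v$ of radius $\varepsilon/3$ about $v$. This ball embeds in $M$, and its volume does not depend on $v$. If $v(\xi,a)\in\Omega_2$, then $x(\xi,a)\in\Omega_3$ for all $x\in B_v$. With constants independent of $v$ and $a$, we get
\begin{align*}
\nu_v\{\xi\mid v(\xi,a)\in\Omega_2\}
&\le C_1\int_{B_v}\nu_x\{\xi\mid x(\xi,a)\in\Omega_3\}\,dx\\
&=C_1\langle\pi(\exp a)\varphi,\psi_v\rangle\le C_2e^{-\kappa|a|}.
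\end{align*}
Here $\pi$ is the representation on $L^2(\Gamma\backslash G)$. It has no non-zero invariant vectors because $\Gamma$ is not a lattice, so Theorem \ref{thm:decay} applies.

The left-hand side vanishes when $|a|<d(v,\Omega_2)$. Sum over a maximal $1$-separated subset of $\fr a^+$, which has polynomial growth. The second assertion of \eqref{eq:small} follows at once, and the first follows from the Borel-Cantelli lemma.

\medskip\noindent{\bf Step 3.} We consider only simplices of dimension at most $i$. Choose a representative $\sigma$ of each orbit and a random chamber $\xi_\sigma$ with law $\nu_{v(\sigma)}$. Make these choices independently and extend them equivariantly.

Define finite sets of chambers $\Xi(\sigma)$ by induction. For a vertex, $\Xi(\sigma)=\{\xi_\sigma\}$. In general, $\Xi(\sigma)$ consists of all chambers of the apartments spanned by $\xi_\sigma$ and $\eta$, where $\eta\in\Xi(\tau)$ and $\tau$ is a proper face of $\sigma$.

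Opposite pairs form an open $G$-orbit of full measure in $\mathcal F\times\mathcal F$. Sending such a pair to the chamber of its apartment in a given position is a $G$-equivariant map to $\mathcal F$, hence a submersion. Also, $\xi_\sigma$ is independent of the chambers attached to proper faces. It follows by induction that $\Xi(\sigma)$ is almost surely defined, and that each of its members has an absolutely continuous law.

These members are obtained from $(\xi_\tau)_{\tau\subset\sigma}$ by finitely many $G$-equivariant maps depending only on $\dim\sigma$. The joint law of $(\xi_\tau)_{\tau\subset\sigma}$ is bounded by a fixed multiple of a power of $\nu_{v(\sigma)}$. Consequently there is a function $\omega$, depending only on $G$, with $\omega(0)=0$ and $\omega(s)\to0$ as $s\to0$, such that
$$\operatorname{Prob}\bigl(\Xi(\sigma)\cap E\ne\emptyset\bigr)\le\omega\bigl(\nu_{v(\sigma)}(E)\bigr)$$
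for every Borel set $E\subset\mathcal F$.

Let $Z_\sigma$ be the event that $\Xi(\sigma)$ is undefined or meets $E^\infty_{v(\sigma)}$. Let $A_\sigma$ be the event that $\Xi(\sigma)$ meets $E_{v(\sigma)}$. By Step 1 there is $D$ such that each of these events depends on at most $D$ variables, and each variable affects at most $D$ of the events $A_\sigma$, counted by orbits. By \eqref{eq:small}, all $Z_\sigma$ are null, and all but finitely many $A_\sigma$ have probability less than $(2D)^{-D}$. Discard the exceptional $A_\sigma$.

We now avoid the remaining events by a greedy form of the Lov\'asz local lemma. Fix the countably many variables one at a time. By Markov's inequality, the values which multiply the conditional probability of a given $A_\sigma$ by more than $2D$ have probability at most $1/(2D)$. Almost every value keeps all $Z_\sigma$ conditionally null. So at each stage we can choose a value which keeps the $Z_\sigma$ null and multiplies the conditional probability of each remaining $A_\sigma$ by at most $2D$.

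Once all variables of $A_\sigma$ are fixed, its conditional probability is less than one, hence zero. We have obtained an equivariant choice of chambers such that
\begin{itemize}
\item[(a)] $\Xi(\sigma)\cap E^\infty_{v(\sigma)}=\emptyset$ for all $\sigma$;
\item[(b)] $\Xi(\sigma)\cap E_{v(\sigma)}=\emptyset$ for all but finitely many orbits of $\sigma$.
\end{itemize}

\medskip\noindent{\bf Step 4.} We construct an equivariant map $\zeta$ from the $i$-skeleton of $\cN$ to $\partial X$. On each simplex $\sigma$ it will be Lipschitz for the Tits metric and take values in the union of the closed chambers of $\Xi(\sigma)$.

Send a vertex $\sigma$ to a point of $\xi_\sigma$. Suppose $\zeta$ is defined on $\partial\sigma$. Since $\dim\partial\sigma\le r-2$, the set of types of points of $\zeta(\partial\sigma)$ has measure zero in the $(r-1)$-dimensional model chamber. So there is a point $p_\sigma\in\xi_\sigma$ which has no antipode in the compact set $\zeta(\partial\sigma)$. Extend $\zeta$ over $\sigma$ by coning to $p_\sigma$ along Tits geodesics. The extension is Lipschitz, and these geodesics lie in the apartments used to define $\Xi(\sigma)$. Doing this for orbit representatives gives $\zeta$.

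Let $F(p,t)$ be the point at distance $t$ from $f(p)$ on the ray towards $\zeta(p)$. The map $F$ is continuous and equivariant. For $p\in\sigma$, this ray stays within distance $1$ of the ray from $v(\sigma)$ to $\zeta(p)$. The latter lies in $V(v(\sigma),\xi)$ for some $\xi\in\Xi(\sigma)$. By (a), $F(\sigma\times[t,\infty))$ misses $\Omega$ for large $t$. By (b), $F(\sigma\times[0,\infty))$ misses $\Omega$ for all but finitely many orbits.

Order the vertices of each simplex equivariantly. Let $\mathbf P\sigma$ be the infinite chain obtained by summing the images under $F$ of the standard prism chains of $\sigma\times[m,m+1]$, $m\ge0$. Then
$$\partial\mathbf P\sigma+\mathbf P\partial\sigma=-f(\sigma).$$
For an $(i-1)$-simplex $\tau$, the value $b(\tau)=-c(\mathbf P\tau)$ is a finite sum, and it is zero for all but finitely many orbits. For an $i$-simplex $\sigma$, only finitely many terms of $\mathbf P\sigma$ meet $\Omega$, so $c(\partial\mathbf P\sigma)=0$. Hence $b(\partial\sigma)=c(f(\sigma))$, and $b$ is the required primitive. For $i=0$ the same identity gives $f^*c=0$.
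\end{proof}

\subsection{Posets of unipotent subgroups}

Let $\Lambda\subset\Gamma$, and let $U$ be a $\Lambda$-rational unipotent subgroup, possibly trivial. Write $\Lambda_U=N_\Lambda(U)$. Denote by $\cU(\Lambda,U)$ the poset of $\Lambda$-rational unipotent subgroups strictly containing $U$, and by $C(\Lambda,U)$ the chain complex of its order complex. Let $\widetilde C(\Lambda,U)$ be the augmented complex, graded so that a chain with $q\ge0$ elements has degree $q$.

We will use the fact that two comparable order-preserving maps of posets are homotopic \cite{q}.

\begin{lemma}\label{lem:filt}
Suppose that $\Lambda$ normalizes $U$, and that
$$H_j\bigl(\Lambda_{U'};\widetilde C(\Lambda_{U'},U')\bigr)=0\qquad\text{for all }U'\in\cU(\Lambda,U).$$
Then $H_j(\Lambda;C(\Lambda,U))=0$.
\end{lemma}

\begin{proof}
Filter $C(\Lambda,U)$ by the dimension of the least element of a chain. The filtration is finite. Its quotients are direct sums, over orbits of $U'$, of complexes induced from the $\Lambda_{U'}$-complexes $\widetilde C(\Lambda,U')$.

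For $U''\in\cU(\Lambda,U')$, the normalizer $N_{U''}(U')$ strictly contains $U'$, since $U''$ is nilpotent. It is rational for the $\Q$-structure of $U''$, so it belongs to $\cU(\Lambda_{U'},U')$. The map $U''\mapsto N_{U''}(U')$ is an order-preserving retraction which lies below the identity. Hence the inclusion $\widetilde C(\Lambda_{U'},U')\subset\widetilde C(\Lambda,U')$ is a quasi-isomorphism. The claim follows from Shapiro's lemma.
\end{proof}

\begin{lemma}\label{lem:poset}
If $\Lambda$ normalizes $U$, then $H_j(\Lambda;\widetilde C(\Lambda,U))=0$ for $j>e(\Lambda)$.
\end{lemma}

\begin{proof}
We use descending induction on $\dim U$, for all $\Lambda$ at once. Note that $U\subset O(\Lambda)$.

If $U\ne O(\Lambda)$, the inclusions $U'\subset U'O(\Lambda)\supset O(\Lambda)$ contract the poset $\cU(\Lambda,U)$. Then $\widetilde C(\Lambda,U)$ is acyclic and there is nothing to prove.

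Let $U=O(\Lambda)$ and $j>e(\Lambda)$. There is an exact sequence
$$H_j(\Lambda;\cA)\to H_j(\Lambda;\widetilde C(\Lambda,U))\to H_{j-1}(\Lambda;C(\Lambda,U)).$$
The first group vanishes by Lemma \ref{lem:e}(1). By Lemma \ref{lem:e}(3), we have $j-1>e(\Lambda_{U'})$ for every $U'\in\cU(\Lambda,U)$. So the last group vanishes by the induction hypothesis and Lemma \ref{lem:filt}.
\end{proof}

\subsection{Homology of the thin part and completion of the proof}

\begin{proposition}\label{prop:thin}
Suppose that $j>n-r$ and that $j>e(\Gamma_U)$ for every $U\in\cU(\Gamma,1)$. Then the map $H_j(M_\varepsilon;\cA)\to H_j(M;\cA)$ is zero.
\end{proposition}

\begin{proof}
Define a simplicial complex $\cP$ with two kinds of vertices: the groups $U\in\cU(\Gamma,1)$, and the submanifolds $Y(T)$ for non-trivial tori $T\subset G$. A simplex consists of two chains, not both empty,
$$U_0\subsetneq\dots\subsetneq U_a,\qquad Y_0\supsetneq\dots\supsetneq Y_b,$$
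such that every $U_p$ preserves every $Y_q$. The group $\Gamma$ acts on $\cP$.

Let $X_\varepsilon$ be the preimage of $M_\varepsilon$. For $x\in X_\varepsilon$ and $\ell(x)<t\le\varepsilon$, consider the group generated by the elements of $\Gamma$ moving $x$ by less than $t$. It is infinite and virtually nilpotent. The identity component $\Delta_t(x)$ of its Zariski closure is therefore a non-trivial connected nilpotent group. It is the product of a central torus $T_t(x)$ and a unipotent group.

If $T_t(x)$ is trivial, let $w_t(x)$ be the vertex $\Delta_t(x)\in\cU(\Gamma,1)$. Otherwise let $w_t(x)=Y(T_t(x))$. The groups $\Delta_t(x)$ increase with $t$, and each centralizes the tori of all the later ones. So for fixed $x$ the vertices $w_t(x)$ span a simplex. Put
$$\Phi(x)=\frac1{\varepsilon-\ell(x)}\int_{\ell(x)}^{\varepsilon}w_t(x)\,dt\ \in\ \cP .$$
Locally in $x$ only finitely many elements of $\Gamma$ are involved, and their displacement functions are continuous. Thus $\Phi:X_\varepsilon\to\cP$ is continuous and equivariant. The map in the statement therefore factors as
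$$H_j(M_\varepsilon;\cA)\to H_j(\Gamma;C_*(\cP))\to H_j(\Gamma;\cA).$$
We show that the middle group is zero.

Filter $C_*(\cP)$ by the number of vertices of the second kind. The first term is $C(\Gamma,1)$. We have $H_j(\Gamma;C(\Gamma,1))=0$ by Lemmas \ref{lem:filt} and \ref{lem:poset} and the assumption on $j$.

The other quotients are direct sums over orbits of chains $Y_0\supsetneq\dots\supsetneq Y_b$. Let $\Lambda\subset\Gamma$ be the stabilizer of such a chain. The stabilizer of each $Y_q$ in $G$ is open in its Zariski closure. So a $\Gamma$-rational unipotent subgroup preserves the chain exactly when it is $\Lambda$-rational. The corresponding summand is therefore induced from $\widetilde C(\Lambda,1)$, shifted up by $b$. By Lemma \ref{lem:poset} it has no homology above degree $b+e(\Lambda)$.

The group $\Lambda$ lies in the Zariski closure $J$ of the stabilizer of $Y_b$, so Lemma \ref{lem:hull} gives $e(\Lambda)\le d(J)=\dim Y_b$. The centralizer of a non-trivial torus is a proper reductive subgroup, so $\dim Y_0\le n-r$ by Proposition \ref{prop:alg}(1). Hence
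$$b+e(\Lambda)\le b+\dim Y_b\le\dim Y_0\le n-r<j,$$
and all the quotients have zero homology in degree $j$.
\end{proof}

We now finish the proof of Theorem \ref{thm:main}. Suppose that $\Gamma$ is not a lattice and that $H_j(\Gamma;\cA)\ne0$ for some $j>n-r$. By Propositions \ref{prop:thick} and \ref{prop:thin}, there is $U\in\cU(\Gamma,1)$ with
\begin{equation}\label{eq:big}
e(\Gamma_U)\ge j.
\end{equation}
Apply Lemma \ref{lem:hull} to $\Gamma_U$. We obtain a group $Q$ with $d(Q)\ge j>n-r$. It is proper in $G$, because it normalizes the non-trivial unipotent group $O=O(\Gamma_U)$. Proposition \ref{prop:alg}(1), applied with $\fr u=\fr o$, shows that $O$ contains a horospherical subgroup. Since $O$ is $\Gamma$-rational, $\Gamma\cap O$ is a cocompact lattice in it. This is the second alternative of the theorem. \qed

\section{Proof of Corollary \ref{cor:main}}

(1) The first assertion is immediate from Theorem \ref{thm:main}. For the second, note that the displacement function of a unipotent element has infimum zero on $X$.

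(2) Let $\Gamma$ be contained in a lattice $\Gamma_1$, and suppose $\hd\Gamma>n-r$. Let $U$ be the unipotent group given by Theorem \ref{thm:main}. Since $\Gamma_1$ has non-trivial unipotent elements, it is not cocompact. By the arithmeticity theorem \cite{mar}, there is a $\Q$-structure on $\fr g$ for which $\Gamma_1$ is commensurable with the group of integral points. Then $U$ is defined over $\Q$, and $\Gamma\cap U$ is commensurable with $U(\Z)$.

Choose a Borel subalgebra $\fr b\subset\fr g_\C$ whose nilradical contains $\fr u_\C$. If the nilradical of a parabolic subalgebra of $\fr g_\C$ lies in $\fr u_\C$, then this parabolic contains $\fr b$, as one sees by taking orthogonal complements for the Killing form. So the sum $\fr h$ of all such nilradicals is again the nilradical of a parabolic subalgebra.

The subalgebra $\fr h$ is non-zero by Theorem \ref{thm:main}. It is invariant under all field automorphisms of $\C$, hence defined over $\Q$. Thus $\exp(\fr h\cap\fr g)$ is a horospherical subgroup which meets $\Gamma$ in a lattice. By Theorem \ref{thm:bm}, $\Gamma$ is a lattice, which is a contradiction.

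(3) Suppose $H_j(\Gamma;\cA)\ne0$ with $j\ge n-1$. Then $j>n-r$, so \eqref{eq:big} holds for some $U$. The group $Q$ given by Lemma \ref{lem:hull} satisfies $d(Q)\ge n-1$ and acts with trace zero on the Lie algebra of $O(\Gamma_U)$. By Proposition \ref{prop:alg}(2), the $\Gamma$-rational group $O(\Gamma_U)$ is horospherical. Theorem \ref{thm:bm} again shows that $\Gamma$ is a lattice, which is a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{bs} U. Bader, R. Sauer, {\it Higher Kazhdan property and unitary cohomology of arithmetic groups}, preprint, 2023.

\bibitem{bgs} W. Ballmann, M. Gromov, V. Schroeder, {\it Manifolds of Nonpositive Curvature}, Birkh\"auser, 1985.

\bibitem{bm} Y. Benoist, S. Miquel, {\it Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020).

\bibitem{bt} M. Boche\'nski, A. Tralle, {\it On solvable compact Clifford-Klein forms}, Proc. Amer. Math. Soc. 145 (2017), 1819--1832.

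\bibitem{bot} A. Borel, J. Tits, {\it \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).

\bibitem{bouc} S. Bouc, {\it Homologie de certains ensembles ordonn\'es}, C. R. Acad. Sci. Paris 299 (1984).

\bibitem{cfm} C. Connell, B. Farb, D. B. McReynolds, {\it A vanishing theorem for the homology of discrete subgroups of $Sp(n,1)$ and $F_4^{-20}$}, J. London Math. Soc. 94 (2016).

\bibitem{cmw} C. Connell, D. B. McReynolds, S. Wang, {\it Homological dimension of discrete subgroups in higher rank simple Lie groups}, preprint, 2025.

\bibitem{kap} M. Kapovich, {\it Homological dimension and critical exponent of Kleinian groups}, Geom. Funct. Anal. 18 (2009).

\bibitem{kl} B. Kleiner, B. Leeb, {\it Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).

\bibitem{ly} E. Leuzinger, R. Young, {\it Filling functions of arithmetic groups}, Ann. of Math. 193 (2021).

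\bibitem{mar} G. A. Margulis, {\it Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{mon} N. Monod, {\it Flatmates and the bounded cohomology of algebraic groups}, preprint, 2024.

\bibitem{mos} G. D. Mostow, {\it Self-adjoint groups}, Ann. of Math. 62 (1955).

\bibitem{oh} H. Oh, {\it Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem{q} D. Quillen, {\it Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978).

\bibitem{qu} J.-F. Quint, {\it Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini}, Travaux Math. 14 (2003).

\bibitem{rag} M. S. Raghunathan, {\it Discrete Subgroups of Lie Groups}, Springer, 1972.

\end{thebibliography}

\end{document}
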